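# The étale local structure of algebraic stacks at points with reductive stabilizer

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an algebraic stack with affine stabilizers is étale-locally of the form $[\operatorname{Spec}A/\mathrm{GL}_N]$ at every point with geometrically reductive stabilizer, in any characteristic, including mixed characteristic. This proves a conjecture of Alper and Halpern-Leistner. It follows that a stack of finite type with affine diagonal over a noetherian base has a separated adequate moduli space if and only if it is $\Theta$-reductive and S-complete. We also prove the coherent completeness conjecture of Alper, Hall and Lim, without assuming a quotient presentation. The main tool is a vanishing theorem in which Steinberg modules play the role of powers of an ample line bundle.

## 1. Introduction

An affine group scheme $H$ of finite type over a field $k$ is *geometrically reductive* if $(H_{\bar k})^0_{\mathrm{red}}$ is reductive. This class contains all reductive groups and all finite group schemes. In characteristic $0$ it coincides with the class of linearly reductive groups. In characteristic $p$, not even $\mathrm{SL}_2$ is linearly reductive.

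A stack is *fundamental* if it is isomorphic to $[\operatorname{Spec}A/\mathrm{GL}_N]$ for some $A$ and $N$. We write $\mathcal G_x$ for the residual gerbe at a point $x$.

### Results

**Theorem A (local structure).** *Let $\mathcal X$ be a quasi-separated algebraic stack with affine stabilizers, locally of finite presentation over a quasi-separated algebraic space $S$. Let $x\in|\mathcal X|$ be any point with geometrically reductive stabilizer. Then there is an étale morphism*
$$f\colon([\operatorname{Spec}A/\mathrm{GL}_N],w)\to(\mathcal X,x)$$
*inducing an isomorphism $\mathcal G_w\cong\mathcal G_x$. If $\mathcal X$ has affine diagonal, $f$ can be chosen affine.*

Let $R$ be a discrete valuation ring with uniformizer $\varpi$. Consider the stacks $[\operatorname{Spec}R[t]/\mathbb G_m]$ and $[\operatorname{Spec}(R[s,t]/(st-\varpi))/\mathbb G_m]$, where $s$ and $t$ have weights $1$ and $-1$. A morphism $\mathcal X\to S$ is *$\Theta$-reductive*, respectively *S-complete*, if it has the unique lifting property for the inclusion of the complement of the closed point in every stack of the first, respectively second, kind [AHH].

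**Theorem B (existence of moduli spaces).** *Let $\mathcal X$ be an algebraic stack of finite type and with affine diagonal over a noetherian algebraic space $S$. Then $\mathcal X$ has an adequate moduli space separated over $S$ if and only if $\mathcal X\to S$ is $\Theta$-reductive and S-complete. This space is proper over $S$ if and only if $\mathcal X\to S$ also satisfies the existence part of the valuative criterion for properness.*

**Theorem C (structure of adequate moduli spaces).** *Let $\pi\colon\mathcal X\to X$ be an adequate moduli space. Assume that $X$ is noetherian and that $\pi$ is of finite type with affine diagonal.*

1. *Étale-locally on $X$, the stack $\mathcal X$ is fundamental. The functors $R^i\pi_*$ preserve coherence.*
2. *If $X$ is the spectrum of a complete local ring, then $\mathcal X$ is fundamental. It is coherently complete and satisfies formal functions along the residual gerbe of its closed point.*

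These results rest on the following vanishing theorem. For a prime $p$, let $\mathrm{St}_r$ be the dual Weyl module of $\mathrm{GL}_N$ over $\mathbb Z$ with highest weight $(p^r-1)(N-1,\dots,1,0)$. Its reduction modulo $p$ is the $r$-th Steinberg module. For $p=0$ put $\mathrm{St}_r=\mathbb Z$. In both cases put $E_r=\operatorname{End}(\mathrm{St}_r)$.

**Theorem D (vanishing).** *Let $k$ be a field of characteristic $p$. Let $A$ be a finitely generated commutative $k$-algebra with an action of $\mathrm{GL}_N$, and let $M$ be a finitely generated equivariant $A$-module. Then there is $r_0$ such that*
$$H^i(\mathrm{GL}_N,E_r\otimes M)=0\qquad\text{for all } i>0,\ r\ge r_0 .$$

### Previous results

For *linearly* reductive stabilizers, Theorem A is due to Alper, Hall and Rydh [AHR1, AHR2]. It was extended to arbitrary points in [AHHR]. The reductive case is the stated long-term goal of Alper, Hall and Lim [AHL]. For closed points it is Conjecture 6.15 in the 2026 survey of Alper and Halpern-Leistner [AH]. They note that there was little evidence beyond linearly reductive or finite discrete stabilizers, and that the conjecture was open even for $[Y/\mathrm{GL}_N]$ with $Y$ a quasi-projective variety.

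Alper, Halpern-Leistner and Heinloth [AHH] proved Theorem B in characteristic $0$. In other characteristics they had to assume the conclusion of Theorem A at closed points.

For good moduli spaces, Theorem C is in [AHR2]. Conjecture 1.1 of [AHL] is the case $\mathcal X=[\operatorname{Spec}A/G]$ of its cohomological assertions, with $G$ smooth, affine and geometrically reductive and $A^G$ complete local. It is proved there when $A^G$ is artinian or the action is trivial. Further formal GAGA and completeness results for quotients by reductive groups appear in [AHTW, §3.2] and [BK, §4.4]. These overlap with Theorem 4.2 below, for which I claim no priority. Theorem C differs in that it assumes no quotient presentation.

When $A$ has a good filtration, Theorem D is essentially due to Srinivas and van der Kallen [SK]; see the "negligible" modules of [K2]. I include a short proof of the case needed. The passage to arbitrary $A$ uses Grosshans degeneration and Frobenius untwisting, as in Touzé–van der Kallen [TK].

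### The idea

As noted in [AHL], coherent completeness alone does not give Theorem A, because of deformation theory. One needs compatible quotient presentations of all the infinitesimal neighbourhoods of $\mathcal G_x$. This amounts to lifting a faithful vector bundle from $\mathcal G_x$ to all orders, and there are infinitely many obstruction groups.

We are free to change the bundle. The direct sum of the obstruction groups is the cohomology of one finitely generated module on the normal cone. By Theorem D, tensoring the bundle with a single Steinberg module kills all of them at once. The same theorem gives coherent completeness and effectivity. We then conclude by Tannaka duality and Artin approximation, following the strategy of [AHR1, AHR2].

## 2. Conventions and quoted results

Outside §3, $G$ denotes $\mathrm{GL}_N$ over $\mathbb Z$. All $G$-modules are rational and all $G$-algebras are commutative. A *lattice* is a $G$-module that is finite free over $\mathbb Z$. A *finite $(G,A)$-module* is a finitely generated equivariant $A$-module.

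For noetherian $A$, finite $(G,A)$-modules are the coherent sheaves on $[\operatorname{Spec}A/G]$, and their sheaf cohomology is Hochschild cohomology. If $M$ is a $G_\Lambda$-module for a ring $\Lambda$, then $H^i(G,M)=H^i(G_\Lambda,M)$.

A noetherian stack $\mathcal W$ is *coherently complete* along a closed substack $\mathcal W_0$ if $\operatorname{Coh}(\mathcal W)\to\varprojlim\operatorname{Coh}(\mathcal W_n)$ is an equivalence. Here $\mathcal W_n$ is the $n$-th infinitesimal neighbourhood of $\mathcal W_0$.

In (F1) and (F2), $A$ is a finitely generated $G$-algebra over a noetherian ring $\Lambda$ with trivial action.

**(F1)** The $\Lambda$-algebra $A^G$ is finitely generated. If $A\to A'$ is a surjection of $G$-algebras, every element of $A'^G$ has a power in the image of $A^G$ [FK]. In particular, if $\mathfrak a+J=A$ for $G$-stable ideals $\mathfrak a$ and $J$, then some $h\in\mathfrak a^G$ satisfies $h\equiv1\bmod J$.

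**(F2)** If $M$ is a finite $(G,A)$-module, each $H^i(G,M)$ is a finite $A^G$-module [K2, Thm. 10.5].

**(F3)** Every finite subset of a $G$-module lies in the image of a $G$-map from a lattice [Se].

**(F4)** (Tannaka duality [HR2, Thm. 1.1].) Let $\mathcal W=[\operatorname{Spec}B/G]$, with $B$ excellent, be coherently complete along $\mathcal W_0$. Let $\mathcal X$ be noetherian with affine stabilizers. Then $\operatorname{Hom}(\mathcal W,\mathcal X)\simeq\varprojlim\operatorname{Hom}(\mathcal W_n,\mathcal X)$.

**(F5)** (Artin approximation [Ar, Thm. 1.12].) Let $R$ be essentially of finite type over $\mathbb Z$, with completion $\hat R$ at a maximal ideal $\mathfrak n$. Let $F$ be a functor from $R$-algebras to sets that commutes with filtered colimits. Given $\xi\in F(\hat R)$ and $c\geq 1$, there are an étale $R$-algebra $R'$ with $R'/\mathfrak nR'=R/\mathfrak n$, and an element $\xi'\in F(R')$, such that $\xi$ and $\xi'$ agree in $F(R/\mathfrak n^c)$.

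**(F6)** (Conrad–de Jong [CJ]; apply [St, Tag 07VF] after localizing at $1+J$.) Let $J$ be an ideal of a noetherian ring $C$, and let $C^a\xrightarrow{\alpha}C^b\xrightarrow{\beta}C$ be exact. For $c\gg0$, every complex $(\alpha',\beta')$ congruent to $(\alpha,\beta)$ modulo $J^c$ satisfies $\operatorname{gr}_J\operatorname{coker}\beta'\cong\operatorname{gr}_J\operatorname{coker}\beta$ as graded $\operatorname{gr}_JC$-modules.

## 3. The vanishing theorem

Theorem D is trivial for $p=0$. Cohomology commutes with field extension, and $H^i(\mathrm{GL}_N,-)=H^i(\mathrm{SL}_N,-)^{\mathbb G_m}$. So in this section we take $k$ algebraically closed of characteristic $p>0$, and $G=\mathrm{SL}_{N,k}$.

Let $B$ be the negative Borel subgroup and $\nabla(\lambda)=\operatorname{ind}_B^G\lambda$. Identify dominant weights with $\mathbb N^{N-1}$ by means of the fundamental weights $\omega_j$, and put $\rho=\sum\omega_j$. We use the following facts from [J].

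- Kempf vanishing: $R^i\operatorname{ind}_B^G\lambda=0$ for $i>0$ and $\lambda$ dominant (II.4.5).
- Modules with a good filtration are $G$-acyclic, and are closed under tensor product (II.4.13, II.4.21).
- The module $\mathrm{St}_r=\nabla((p^r-1)\rho)$ is self-dual, and is injective over the Frobenius kernel $G_r$. For $r\ge s$ one has $\mathrm{St}_r\cong\mathrm{St}_s\otimes\mathrm{St}_{r-s}^{(s)}$ (II.3.17–19, II.10.2).
- The algebra $D=\bigoplus_\lambda\nabla(\lambda)$ is generated by the $\nabla(\omega_j)$ (II.14.20).

Call a $G$-module $M$ *eventually acyclic* if there is $r_0$ such that $H^i(G,E_r\otimes M)=0$ for all $i>0$ and $r\ge r_0$. Cohomology commutes with filtered colimits. Hence a module with an exhaustive increasing filtration indexed by $\mathbb N$ is eventually acyclic if its associated graded module is.

**Lemma 3.1.** *Let $V$ be a finite-dimensional $G$-module. There is $r_0$ such that $H^i(G,E_r\otimes V\otimes\nabla(\mu))=0$ for all $i>0$, all $r\ge r_0$ and all dominant $\mu$.*

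*Proof.* Take $r$ so large that $(p^r-1)\rho+\nu$ is dominant for every weight $\nu$ of $V$. By Kempf vanishing,
$$\mathrm{St}_r\otimes V=\operatorname{ind}_B^G((p^r-1)\rho\otimes V)$$
has a good filtration. So does its tensor product with $\mathrm{St}_r^*\otimes\nabla(\mu)$. ∎

For $J\subset\{1,\dots,N-1\}$, let $Q_J\supset B$ be the parabolic subgroup with character group $\bigoplus_{j\in J}\mathbb Z\omega_j$. For $\lambda\in\mathbb N^J$, write $\lambda\ge c$ if $\lambda_j\geq c$ for all $j\in J$. For $Q=Q_J$ and any $Q$-module $W$ there is a spectral sequence
$$H^a(G,E_r\otimes R^b\operatorname{ind}_Q^GW)\Rightarrow H^{a+b}(Q,E_r\otimes W).\tag{1}$$

**Lemma 3.2.** *Let $Q=Q_J$, and let $W$ be a $Q$-module with finitely many distinct weights. There are $c$ and $r_0$ such that $H^i(Q,E_r\otimes W\otimes\lambda)=0$ for all $i>0$, all $r\ge r_0$ and all $\lambda\in\mathbb N^J$ with $\lambda\ge c$.*

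*Proof.* The module $W$ is a filtered union of finite-dimensional modules whose composition factors lie in one finite set. It suffices to treat those factors, so assume that $W$ is finite-dimensional.

The character $\omega=\sum_{j\in J}\omega_j$ defines an ample line bundle on $G/Q$. By global generation, every finite-dimensional $Q$-module is a quotient of some $V\otimes(-a\omega)$, with $V$ a finite-dimensional $G$-module and $a\ge0$. Put $d=\dim G/Q$ and choose an exact sequence
$$0\to Z\to F_d\to\dots\to F_0\to W\to0,\qquad F_j=V_j\otimes(-a_j\omega).$$
It gives a triangle $F_\bullet\to W\xrightarrow{e}Z[d+1]$ in the derived category of $Q$-modules.

The map $\mathrm{id}_{\mathrm{St}_r}\otimes e$ is an element of $H^{d+1}(Q,E_r\otimes W^*\otimes Z)$. The modules $R^b\operatorname{ind}_Q^G(W^*\otimes Z)$ are finite-dimensional and vanish for $b>d$. By (1) and Lemma 3.1, this group is zero for $r\gg0$. For such $r$ the map $\mathrm{id}_{E_r}\otimes e\otimes\mathrm{id}_\lambda$ is zero for every $\lambda$. Hence
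$$H^i(Q,E_r\otimes F_\bullet\otimes\lambda)\to H^i(Q,E_r\otimes W\otimes\lambda)$$
is surjective.

Let $c=\max a_j$. For $\lambda\ge c$, Kempf vanishing gives
$$H^i(Q,E_r\otimes F_j\otimes\lambda)=H^i(G,E_r\otimes V_j\otimes\nabla(\lambda-a_j\omega)).$$
By Lemma 3.1 this vanishes for $i>0$ once $r$ exceeds a bound independent of $\lambda$. The complex $F_\bullet$ lies in cohomological degrees $\le0$, so the source of the surjection vanishes for $i>0$. ∎

**Lemma 3.3.** *Let $P$ be a finitely generated $k$-algebra with trivial action. Every finite $(G,D\otimes P)$-module is eventually acyclic.*

*Proof.* Put $D_J=\bigoplus_{\lambda\in\mathbb N^J}\nabla(\lambda)$. We first show, by induction on $|J|$, that every $\mathbb N^J$-graded finite $(G,D_J\otimes P)$-module $M$ is eventually acyclic. Here $P$ has degree $0$ and $G$ preserves degrees.

Let $Q=Q_J$. The ring $D_J$ is the multihomogeneous coordinate ring of $G/Q\subset\prod_{j\in J}\mathbb P(\nabla(\omega_j))$. So $M$ defines an equivariant coherent sheaf on $G/Q\times\operatorname{Spec}P$. Its restriction to $\{eQ\}\times\operatorname{Spec}P$ is a $Q$-module $W$. This module is finite over $P$, so it has finitely many weights.

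By Serre's theorems for products of projective spaces, there is $c$ such that for $\lambda\ge c$,
$$M_\lambda=\operatorname{ind}_Q^G(W\otimes\lambda),\qquad R^b\operatorname{ind}_Q^G(W\otimes\lambda)=0\quad(b>0).$$
After increasing $c$, Lemma 3.2 and (1) show that $\bigoplus_{\lambda\ge c}M_\lambda$ is eventually acyclic. If $J=\emptyset$, this is all of $M$.

Every remaining $M_\lambda$ is a summand of one of the finitely many modules
$$\bigoplus_{\mu:\ \mu_j=a}M_\mu\qquad(j\in J,\ 0\le a<c).$$
Each of these is a graded finite module over $D_{J\setminus\{j\}}\otimes P$, so it is eventually acyclic by induction. This proves the graded case.

Now let $M$ be any finite $(G,D\otimes P)$-module, generated by a finite-dimensional $G$-submodule $V$. Order $\mathbb N^{N-1}$ by total degree and then lexicographically. This order is compatible with addition, and each element has finitely many predecessors. Filter $M$ by
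$$M_{\preceq\lambda}=\sum_{\mu\preceq\lambda}(\nabla(\mu)\otimes P)V .$$
The associated graded module is a graded quotient of $D\otimes P\otimes V$. It is eventually acyclic, and hence so is $M$. ∎

**Proof of Theorem D.** Replacing $A$ by the square-zero extension $A\oplus M$, it suffices to show that $A$ is eventually acyclic.

Let $U$ be the unipotent radical of the positive Borel subgroup, and let $P=A^U=\bigoplus P_\lambda$, graded by weight. Give $P$ the trivial $G$-action. We use the following results of Grosshans [Gr] and Mathieu [Ma]; see [K1, §2.2 and Lemma 2.3] or [TK, §1].

- The algebra $P$ is finitely generated.
- There is an exhaustive filtration $A_{\le0}\subset A_{\le1}\subset\cdots$ by $G$-submodules such that $\operatorname{gr}A$ is a $G$-subalgebra of
$$H=\bigoplus_\lambda\nabla(\lambda)\otimes P_\lambda\subset D\otimes P .$$
- The algebra $H$ is finitely generated, and there is $s$ such that $h^{p^s}\in\operatorname{gr}A$ for all $h\in H$.

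Give $\nabla(\lambda)\otimes P_\mu$ the degree $\lambda-\mu$. Then $H$ is the degree zero part of $D\otimes P$. So any finite $(G,H)$-module $L$ is a $G$-summand of $L\otimes_H(D\otimes P)$, and is eventually acyclic by Lemma 3.3. Since $G$ and $D$ are defined over $\mathbb F_p$, the base change of $H$ along the $s$-th Frobenius of $k$ is
$$H'=\bigoplus_\lambda\nabla(\lambda)\otimes P^{(s)}_\lambda .$$
By the same argument, finite $(G,H')$-modules are eventually acyclic.

The relative Frobenius $H'\to H$ is finite, and its image lies in $\operatorname{gr}A$. It is equivariant when $G$ acts on $H'$ through $G\to G/G_s\cong G$. Thus $\operatorname{gr}A$ is a finite $H'$-module. As $H'$ is noetherian and $G_s$ acts trivially on it,
$$L=(E_s\otimes\operatorname{gr}A)^{G_s}$$
is a finite $(G/G_s,H')$-module. Regard it as a $(G,H')$-module through $G/G_s\cong G$.

For $r\ge s$ we have $E_r\cong E_s\otimes E_{r-s}^{(s)}$. The module $E_r\otimes\operatorname{gr}A$ has $\mathrm{St}_s$ as a tensor factor, so it is $G_s$-injective. The Hochschild–Serre spectral sequence for $G_s\subset G$ therefore gives
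$$H^i(G,E_r\otimes\operatorname{gr}A)=H^i(G,E_{r-s}\otimes L).$$
For $r\gg0$ the right side vanishes for all $i>0$. So $\operatorname{gr}A$ is eventually acyclic, and hence so is $A$. ∎

## 4. Coherent completeness of fundamental stacks

Again let $G=\mathrm{GL}_N$ over $\mathbb Z$. An *adic system* is a sequence of surjections of noetherian $G$-algebras $\cdots\to B_1\to B_0$ such that $\ker(B_n\to B_m)=I_n^{m+1}$ for $m\le n$, where $I_n=\ker(B_n\to B_0)$. A *coherent module* over it is a system of finite $(G,B_n)$-modules $M_n$ with isomorphisms $M_n\otimes_{B_n}B_{n-1}\cong M_{n-1}$.

**Lemma 4.1.** *Suppose that $B_0$ is finitely generated over a field $k\subset B_0^G$. Let $(M_n)$ be a coherent module, and let $\Sigma\subset M_m$ be finite. Then there are a lattice $V$ and compatible $G$-maps $V\to M_n$, for all $n$, whose image in $M_m$ contains $\Sigma$.*

*Proof.* By (F3), choose a lattice $V_0$ and a map $\phi\colon V_0\to M_m$ whose image contains $\Sigma$. Put $K_n=\ker(M_n\to M_{n-1})$, with $M_{-1}=0$. Then $\bigoplus K_n$ is a quotient of $\operatorname{Sym}_{B_0}(I_1)\otimes_{B_0}M_0$, so it is a finite module over a finitely generated $G$-algebra over $k$. By Theorem D there is one $r$ with
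$$H^1(G,E_r\otimes V_0^*\otimes K_n)=0\quad\text{for all }n .$$

Put $V=E_r\otimes V_0$. Since $E_r$ is self-dual, each map $\operatorname{Hom}_G(V,M_n)\to\operatorname{Hom}_G(V,M_{n-1})$ is surjective. So $\operatorname{tr}\otimes\phi\colon V\to M_m$ lifts to all levels. It has the same image as $\phi$, because $\operatorname{tr}\colon E_r\to\mathbb Z$ is surjective. ∎

**Theorem 4.2.** *Let $A$ be a $G$-algebra that is finitely generated over $R=A^G$, where $(R,\mathfrak m)$ is a complete noetherian local ring. Let $I$ be a $G$-stable ideal with $\mathfrak mA\subset I\ne A$.*

1. *For every finite $(G,A)$-module $M$ and every $i$, we have $H^i(G,M)=\varprojlim H^i(G,M/I^nM)$.*
2. *The stack $[\operatorname{Spec}A/G]$ is coherently complete along $[\operatorname{Spec}(A/I)/G]$.*

*Proof.* (1) This is the usual argument for formal functions; compare [AHL, §4]. Put $L_n=H^i(G,I^nM)$. Apply (F1) and (F2) to the Rees algebra of $I$. They show that $\bigoplus L_n$ is a finite module over the finitely generated $R$-algebra $\bigoplus(I^n)^G$. Choose $e\ge1$ bounding the degrees of generators of both. For $n>e$,
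$$L_n=\sum_{a=1}^e(I^a)^G\cdot L_{n-a}.$$
Since $(I^a)^G\subset\mathfrak m$, the transition map $L_n\to L_{n-e}$ has image in $\mathfrak mL_{n-e}$. Iterating and using Krull's intersection theorem, we get $\varprojlim L_n=0$.

By Matlis duality, $\varprojlim$ is exact on systems of finite $R$-modules. Apply it to the long exact sequences of $0\to I^nM\to M\to M/I^nM\to0$. This gives (1).

(2) Consider the map
$$\operatorname{Hom}_{G,A}(M',M)\to\varprojlim\operatorname{Hom}_{G,A}(M',M/I^nM).$$
By (1) it is bijective when $M'=A\otimes V$ for a lattice $V$. Both sides are left exact in $M'$, and by (F3) every finite $M'$ has a presentation by such modules. So completion is fully faithful.

Let $\mathfrak M=(M_n)$ be a coherent module over $(A/I^{n+1})$. Apply Lemma 4.1 to generators of $M_0$. By Nakayama's lemma we get a surjection $(A\otimes V)^\wedge\to\mathfrak M$. Coherent modules form an abelian category, namely that of coherent sheaves on the formal completion [AHL, §3]. Repeating the argument for the kernel gives a presentation
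$$(A\otimes V')^\wedge\to(A\otimes V)^\wedge\to\mathfrak M\to0 .$$
By full faithfulness, the first arrow comes from a map $A\otimes V'\to A\otimes V$. The cokernel of that map has completion $\mathfrak M$. ∎

## 5. Proof of Theorem A

The following lemma adapts an argument of [AHR1, AHR2].

**Lemma 5.1.** *Let $\mathcal W$ be fundamental and let $\mathcal Y$ have affine diagonal. Let $g\colon\mathcal W\to\mathcal Y$ have quasi-finite diagonal. Then the set of points at which $g$ is injective on stabilizer group schemes is open. If it is all of $|\mathcal W|$, then $g$ is affine.*

*Proof.* Let $Y\to\mathcal Y$ be smooth with $Y$ affine. Then $\mathcal W_Y$ is affine over $\mathcal W$, so it is fundamental. It has an adequate moduli space and quasi-finite separated diagonal, so it has finite inertia [Al, Thm. 8.3.2]. The locus where a finite group scheme is trivial is open. If the inertia is trivial everywhere, $\mathcal W_Y$ is an adequately affine algebraic space, and hence is affine [Al, Thm. 4.3.1]. ∎

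### Step 0. Reduction to finite type over $\mathbb Z$

For an étale morphism $\mathcal W\to\mathcal X$, a point $w$ as in the theorem exists exactly when some open substack of $\mathcal W\times_{\mathcal X}\mathcal G_x$ maps isomorphically onto $\mathcal G_x$. This condition is stable under pointed base change. For the last assertion of the theorem, Lemma 5.1 shows that it suffices to make $f$ representable.

Replace $S$ by an affine étale neighbourhood of the image of $x$ with trivial residue field extension. Replace $\mathcal X$ by a quasi-compact open neighbourhood of $x$. Then $\mathcal X$ is the base change of a finitely presented stack over an affine scheme of finite type over $\mathbb Z$. This model can be chosen with affine stabilizers [HR1, Thm. 2.8], and with affine diagonal if $\mathcal X$ has affine diagonal. Geometric reductivity is insensitive to field extension.

We may therefore assume that $\mathcal X$ is of finite presentation over $\mathbb Z$. The point $x$ need not be closed.

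### Step 1. The infinitesimal neighbourhoods of $x$

Let $\mathcal Z$ be the reduced closure of $x$, with ideal $\mathcal I$. By generic flatness of inertia, we may shrink $\mathcal X$ so that $\mathcal Z$ is a gerbe over an integral affine scheme $Z$ of finite type over $\mathbb Z$. Let $k$ be the function field of $Z$, of characteristic $p\geq 0$. Then $\mathcal G_x=\mathcal Z\times_Z\operatorname{Spec}k$.

Each nonzero $t\in\Gamma(Z,\mathcal O_Z)$ defines an open substack $\{t\ne0\}$ of $V(\mathcal I^{n+1})$, and the inclusion is affine. Let $\mathcal X_n$ be the inverse limit of these open substacks. On a smooth affine chart of $\mathcal X$, it is a localization of $V(\mathcal I^{n+1})$.

Thus $\mathcal X_n$ is noetherian, $\mathcal X_0=\mathcal G_x$, and $\mathcal X_m\subset\mathcal X_n$ is cut out by $\mathcal I^{m+1}$. The ideal of $\mathcal X_{n-1}$ in $\mathcal X_n$ is
$$\mathcal N_n=(\mathcal I^n/\mathcal I^{n+1})|_{\mathcal G_x}.$$

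### Step 2. Compatible quotient presentations

Call a vector bundle on $\mathcal G_x$ *faithful* if the stabilizer group scheme acts faithfully on its fibre. Such bundles exist. Indeed, over a finite extension $k'/k$ the gerbe becomes $BH$, and we can push a faithful representation of $H$ forward along $BH\to\mathcal G_x$.

The frame bundle of a faithful bundle of rank $\ell$ becomes $\mathrm{GL}_\ell/H$ over $k'$. This is affine because $H$ is geometrically reductive [Al, Thm. 9.4.1]. So the frame bundle of any faithful bundle is an affine scheme of finite type over $k$.

In particular, we can write $\mathcal G_x=[\operatorname{Spec}\Gamma_0/\mathrm{GL}_\ell]$. The algebra $\bigoplus\mathcal N_n$ corresponds to a finitely generated $\mathrm{GL}_\ell$-algebra $\Gamma$ over $k$. Let $W$ be the sum of the trivial and the standard representation of $\mathrm{GL}_\ell$. Choose $r$ as in Theorem D for the $\Gamma$-module $\operatorname{End}(W)\otimes\Gamma$. Let $\mathcal V_0$ be the bundle on $\mathcal G_x$ associated with $\mathrm{St}_r\otimes W$. Then
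$$H^i(\mathcal G_x,\mathcal End(\mathcal V_0)\otimes\mathcal N_n)=0\qquad\text{for all }i>0,\ n\ge0.\tag{2}$$

The bundle $\mathcal V_0$ is faithful. Indeed, a point of $\mathrm{GL}_\ell$ with values in any $k$-algebra that acts trivially on both $\mathrm{St}_r$ and $\mathrm{St}_r\otimes k^\ell$ is the identity.

Suppose that $\mathcal V_0$ has been lifted to a bundle on $\mathcal X_{n-1}$. The obstruction to lifting that bundle to $\mathcal X_n$ lies in the group (2) with $i=2$. So $\mathcal V_0$ extends to a compatible system of vector bundles $\mathcal V_n$ on the $\mathcal X_n$.

Let $N=\operatorname{rank}\mathcal V_0$ and $G=\mathrm{GL}_N$. The frame bundle of $\mathcal V_n$ is a nilpotent thickening of the frame bundle of $\mathcal V_0$, which is affine. It has trivial stabilizers, so it is an algebraic space, and it is therefore affine. We obtain an adic system $(B_n)$ with
$$\mathcal X_n=[\operatorname{Spec}B_n/G],$$
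where $B_0$ is finitely generated over $B_0^G=k$.

### Step 3. A coefficient ring

Let $t_1,\dots,t_d$ be a transcendence basis of $k$ over its prime field. By (2) with $i=1$, each endomorphism $t_j\cdot\mathrm{id}$ of $\mathcal V_0$ lifts compatibly to all the $\mathcal V_n$. Taking determinants lifts $t_j^N$ to $\varprojlim B_n^G$.

These lifts define a map $\mathbb Z[T]=\mathbb Z[T_1,\dots,T_d]\to\varprojlim B_n^G$. Its composite with the projection to $k$ has kernel $(p)$. Let $\Lambda$ be the localization of $\mathbb Z[T]$ at this prime ideal. Then $(B_n)$ is a system of $G$-algebras over $\Lambda$, and $k$ is finite over the residue field of $\Lambda$. Hence $B_0$ is finitely generated over $\Lambda$, and so is $B_1$.

### Step 4. Effectivity

Apply Lemma 4.1 to the module $(B_n)$ and a finite set of $\Lambda$-algebra generators of $B_1$. We obtain a lattice $V$ and compatible maps of $G$-algebras
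$$C=\Lambda\otimes\operatorname{Sym}V\to B_n .$$
The map to $B_1$ is surjective, so all of them are surjective by Nakayama's lemma for nilpotent ideals. Put $J=\ker(C\to B_0)$. Then $(B_n)$ is a coherent quotient of $(C/J^{n+1})$.

By (F1), $R=C^G$ is finitely generated over $\Lambda$. The ideal $\mathfrak n=J\cap R$ is maximal, because $R/\mathfrak n$ lies between the residue field of $\Lambda$ and its finite extension $k$. Let $\hat R$ be the $\mathfrak n$-adic completion, and put $\hat C=C\otimes_R\hat R$. By flatness $\hat C^G=\hat R$. Also $\hat C/J^{n+1}\hat C=C/J^{n+1}$.

By Theorem 4.2, the surjection $(C/J^{n+1})\to(B_n)$ is the completion of a map of finite $(G,\hat C)$-modules $\hat C\to B$. Its cokernel has zero completion, so it is zero. Hence $B=\hat C/K$ for a $G$-stable ideal $K$, and $B/J^{n+1}B=B_n$.

The stack $\hat{\mathcal W}=[\operatorname{Spec}B/G]$ is coherently complete along $\mathcal X_0$. This follows from Theorem 4.2 for $\hat C$: if $K$ kills all truncations of a finite $(G,\hat C)$-module $M$, then $M\to M/KM$ is an isomorphism after completion, and so is an isomorphism.

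The ring $B$ is of finite type over $\hat R$, so it is excellent. By (F4), the maps $\mathcal X_n\to\mathcal X$ come from a morphism
$$\hat f\colon\hat{\mathcal W}\to\mathcal X .$$

### Step 5. Approximation

We use the method of [CJ] and [AHR1, App. A]. Choose an exact sequence, not necessarily equivariant,
$$\hat C^a\xrightarrow{\alpha}\hat C^b\xrightarrow{\beta}\hat C\to B\to0 .$$

For an $R$-algebra $R'$, put $C'=C\otimes_RR'$. Let $F(R')$ be the set of triples $(\alpha',\beta',f')$ in which

- $C'^a\xrightarrow{\alpha'}C'^b\xrightarrow{\beta'}C'$ is a complex such that $\operatorname{im}\beta'$ is a $G$-stable ideal, and
- $f'$ is an isomorphism class of morphisms $[\operatorname{Spec}(\operatorname{coker}\beta')/G]\to\mathcal X$.

The functor $F$ commutes with filtered colimits, because $C$ is finitely presented over $R$ and $\mathcal X$ is finitely presented over $\mathbb Z$.

Take $c\ge2$ large enough for (F6), and apply (F5) to $(\alpha,\beta,\hat f)\in F(\hat R)$. We get an étale $R$-algebra $R'$ and a triple $(\alpha',\beta',f')$. Put $B'=\operatorname{coker}\beta'$ and $\mathcal W'=[\operatorname{Spec}B'/G]$. Since $\mathfrak n\subset J$ and $C'/J^nC'=\hat C/J^n\hat C$ for all $n$, the following hold.

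**(a)** $B'/J^2B'=B_1$, and $f'$ restricts on $[\operatorname{Spec}B_1/G]=\mathcal X_1$ to the canonical map to $\mathcal X$.

**(b)** $J^nB'/J^{n+1}B'\cong J^nB/J^{n+1}B$ as $B_0$-modules, for all $n$.

The algebra $B'$ is of finite type over $\Lambda$. So $B'=A\otimes_{\mathbb Z[T]}\Lambda$ for a finitely generated $G$-algebra $A$ over $\mathbb Z[T]$. After inverting an element of $\mathbb Z[T]\setminus(p)$ in $A$, the map $f'$ extends to
$$f\colon\mathcal W=[\operatorname{Spec}A/G]\to\mathcal X .$$

Let $\mathcal J$ be the ideal sheaf on $\mathcal W'$ defined by $JB'$. By (a), $V(\mathcal J)\cong\mathcal G_x$. Let $w\in|\mathcal W|$ be the image of its unique point. Since $B'$ is a localization of $A$, we have $\mathcal G_w=V(\mathcal J)$. So $f$ induces $\mathcal G_w\cong\mathcal G_x$.

### Step 6. The map $f$ is étale near $w$

By (a), $\mathcal J=\mathcal I\mathcal O_{\mathcal W'}+\mathcal J^2$. By Nakayama's lemma, $\mathcal J=\mathcal I\mathcal O_{\mathcal W'}$ near $w$. Hence the natural maps
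$$\mathcal N_n=f'^*(\mathcal I^n/\mathcal I^{n+1})|_{\mathcal G_w}\to\mathcal J^n/\mathcal J^{n+1}$$
are surjective. By (b), their source and target are isomorphic finite $B_0$-modules. So these maps are bijective.

Moreover, $\mathcal G_w\cong\mathcal G_x\to\mathcal Z$ is flat. The local criterion for flatness [Mat, Thm. 22.3], applied on smooth charts, shows that $f'$ is flat at $w$. Hence $f$ is flat at $w$.

The equality $\mathcal J=\mathcal I\mathcal O_{\mathcal W'}$ near $w$ also shows that $f^{-1}(\mathcal Z)$ agrees near $w$ with the reduced closure $\mathcal Z'$ of $w$ in $\mathcal W$. The map $\mathcal Z'\to\mathcal Z$ is a morphism of integral stacks of finite presentation over $\mathbb Z$, and it is an isomorphism on generic residual gerbes. As in Step 1, these gerbes are limits of dense open substacks. So the map restricts to an isomorphism between dense open substacks.

Thus, on a neighbourhood of $w$, the map $f$ is flat and its base change to $\mathcal Z$ is an open immersion. By the fibrewise criterion, $f$ is étale on an open neighbourhood of $w$.

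### Step 7. Shrinking

Every open neighbourhood of $w$ in $\mathcal W$ contains one of the form $[\operatorname{Spec}A[1/h]/G]$ with $h\in A^G$. To see this, let $\mathfrak a$ be a $G$-stable ideal defining its complement. Then $\mathfrak aB'+JB'=B'$. By (F1), some element of $(\mathfrak aB')^G=\mathfrak a^G\otimes_{\mathbb Z[T]}\Lambda$ does not vanish at $w$. Clearing denominators gives $h$.

We may therefore assume that $f$ is étale everywhere. If $\mathcal X$ has affine diagonal, Lemma 5.1 lets us shrink once more so that $f$ is representable. This proves Theorem A. ∎

## 6. Applications

If a stack has an adequate moduli space, the residual gerbe at a closed point is adequately affine. So the stabilizer of that point is geometrically reductive [Al, §9.3].

**Proof of Theorem B.** A noetherian stack with affine stabilizers is *locally reductive* if every closed point has a pointed étale neighbourhood that is fundamental and induces an isomorphism of stabilizers at the marked point. By [AHH, Thm. 5.4], Theorem B holds when $\mathcal X$ is locally reductive.

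Either of the two conditions in the theorem implies that the closed points of $\mathcal X$ have geometrically reductive stabilizers. For the existence of an adequate moduli space this was just noted. For S-completeness it is [AHH, Prop. 3.47]. In both cases, Theorem A shows that $\mathcal X$ is locally reductive. ∎

**Proof of Theorem C.** We use Luna's fundamental lemma for adequate moduli spaces [AHR2, Thm. 3.14], in the following form.

> Let $f\colon\mathcal W\to\mathcal X$ be an étale representable morphism of stacks with adequate moduli spaces $W$ and $X$. Suppose that $w$ and $f(w)$ are closed, and that $f$ induces an isomorphism of stabilizers at $w$. After shrinking $W$ around the image of $w$, the map $W\to X$ is étale and $\mathcal W=\mathcal X\times_XW$.

(1) Adequate moduli spaces commute with flat base change. By a limit argument, we may assume that $X$ is a local scheme. Apply Theorem A at the unique closed point $x$ of $\mathcal X$, with $f$ affine. The point $w$ is closed, because $f^{-1}(x)$ is closed and discrete. The fundamental lemma now gives the first claim. The second follows from (F2) and flat base change.

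(2) Since $X$ is henselian, (1) gives a finite étale cover $X'\to X$ such that $\mathcal X\times_XX'$ is fundamental. Push its tautological vector bundle forward to $\mathcal X$. The stabilizers of $\mathcal X$ act faithfully on the resulting bundle, so its frame bundle is an algebraic space. This space is affine over $\mathcal X$, so it is adequately affine, and hence affine [Al, Thm. 4.3.1]. Thus $\mathcal X$ is fundamental.

Now apply Theorem 4.2 to the ideal $I$ of $\mathcal G_x$. The groups $H^i(G,M/I^nM)$ have finite length by (F2), so their $\varprojlim^1$ vanishes. Hence Theorem 4.2(1) also gives formal functions in the sense of [AHL], namely $H^i(\mathcal X,\mathcal F)=H^i(\hat{\mathcal X},\hat{\mathcal F})$. ∎

Finally, we record what Theorem A says about group actions.

**Corollary 6.1.** *Let $H$ be an affine group scheme of finite type over a field $k$, acting on a quasi-separated algebraic space $Y$ of finite type over $k$. Let $y\in Y(k)$ have geometrically reductive stabilizer. Then there are an affine $H$-scheme $Y'$, an equivariant étale map $Y'\to Y$, and a point $y'\in Y'(k)$ over $y$ with the same stabilizer.*

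*Proof.* Shrink $Y$ so that the orbit of $y$ is closed. Apply Theorem A to $[Y/H]$; the resulting point $w$ is closed. The composite $\mathcal W\to[Y/H]\to BH$ has quasi-finite diagonal and is injective on the stabilizer of $w$. By Lemma 5.1 and (F1), it becomes affine after inverting an invariant function that does not vanish at $w$. Take $Y'=\mathcal W\times_{BH}\operatorname{Spec}k$. ∎
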